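\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{sbthm}[subsubsection]{Theorem}
\newtheorem{sbprop}[subsubsection]{Proposition}
\newtheorem{sblem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{sbpara}[subsubsection]{}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\Ql}{\Q_\ell}
\newcommand{\Kb}{{\overline K}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\DM}{\mathrm{DM}}
\newcommand{\bV}{\mathbf V}\newcommand{\bI}{\mathbf I}\newcommand{\bH}{\mathbf H}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\fs}{\mathfrak s}\newcommand{\wc}{\mathbf t}

\begin{document}
\title{The weight-monodromy conjecture for logarithmic abelian varieties over curves}
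\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Over a $p$-adic field with $p$ odd, we prove the weight-monodromy conjecture for curves with coefficients in the tensor powers of the Tate module of any abelian scheme. It follows for the toroidal compactifications of the total space, in every dimension.
\end{abstract}

\begin{center}{\small\bf R\'esum\'e}\end{center}
\begin{quotation}
{\small\noindent Sur un corps $p$-adique avec $p$ impair, nous d\'emontrons la conjecture de monodromie-poids pour les compactifications toro\"\i dales des sch\'emas ab\'eliens sur une courbe, en toute dimension.}
\end{quotation}

\section*{Contents}

\noindent\S1. Weights and algebraic classes

\noindent\S2. The results and their proofs

\noindent\S3. Rationality

\noindent\S4. Complements

\section*{Introduction}

We prove Deligne's weight-monodromy conjecture in mixed characteristic for one-parameter families of abelian varieties. Let $K$ be a finite extension of $\Q_p$ with $p$ odd, let $\ell\ne p$, and let $A$ be an abelian scheme over a smooth curve $U$ over $K$. Our results are (1) and (2) below. Nothing is assumed about the dimension, the endomorphisms or the reduction of $A$, or about the curve.

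(1) The conjecture holds for the intersection cohomology of the compactified curve with coefficients in any tensor power of $V_\ell A$ (Theorem \ref{t:main}).

(2) It holds in all degrees for the smooth toroidal compactifications of $A$, that is, the smooth proper models of the log abelian variety extending $A$ (Theorem \ref{t:total}).

The conjecture is known for abelian varieties (\cite{SGA7}), in equal characteristic (\cite{WII}), for surfaces (\cite{RZ}, \cite{dJ}), for varieties uniformized by Drinfeld spaces (\cite{Ito}), and for complete intersections in toric varieties (\cite{Sch}). Recent cases are hyper-K\"ahler varieties (\cite{IZ}) and varieties whose log special fiber lifts (\cite{Nak}). The classical instance of (1) is the universal family over a modular or Shimura curve, which is treated with automorphic forms (\cite{Car}). In general the conjecture is open from dimension three on.

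Our starting point is the proper moduli space of log abelian varieties of Kajiwara, Kato and Nakayama (\cite{KKN}). It extends $A$ to a log abelian variety over a semistable model of $U$. A failure of the conjecture then gives a subharmonic function on the dual graph, and we conclude by the maximum principle. The idea of deducing the conjecture from positivity is due to Rapoport--Zink \cite{RZ} and M.~Saito \cite{Sai}.

Positivity needs $\Q$-structures. At a single point of the special fiber they come from the Tate conjecture and the Hodge standard conjecture for abelian varieties over finite fields. These follow, by theorems of Milne, from the recent preprint \cite{OAI}, on which our results therefore depend (Theorem \ref{t:input}). We must also show that parallel transport along a component of the special fiber preserves the $\Q$-structures. This does not reduce to a statement about endomorphisms: in characteristic $p$ even $G_2$ occurs as a monodromy group (\cite{Bu}). We obtain it by showing that intersection numbers of Andr\'e's motivated cycles are rational.

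The paper has four sections. Section 1 fixes notation and states the results we quote. Section 2 proves (1) and (2), granting the statement on parallel transport. That statement is proved in Section 3. Section 4 lists further cases and the limits of the method.

\section{Weights and algebraic classes}

\subsection{Pure representations}

\begin{sbpara}\label{pure}
Throughout, $p$ is odd and $\ell\neq p$. The field $K$ is finite over $\Q_p$, with uniformizer $\pi$ and residue field $\mathbb F_q$, and $k=\overline{\mathbb F}_q$. Frobenius means geometric Frobenius. We trivialize $\Ql(1)$ as a vector space, and write twists when the action of Frobenius matters.

An $\ell$-adic representation of $G_K$ has a monodromy operator $N$ and a monodromy filtration $M$. It is {\it pure of weight $w$} if the eigenvalues of Frobenius on $\gr^M_i$ are Weil numbers of weight $w+i$. The weight-monodromy conjecture says that $H^i(X_\Kb,\Ql)$ is pure of weight $i$ for $X$ smooth and proper over $K$.

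Purity can be checked after a finite extension of $K$. It is preserved by direct summands, duals and tensor products. Pure representations of a fixed weight are stable under kernels, cokernels and extensions.
\end{sbpara}

\begin{sbpara}
If Frobenius acts on $W$, the {\it Tate part} $W^\tau$ is the sum of the generalized eigenspaces whose eigenvalues are roots of unity. The functor $W\mapsto W^\tau$ is exact.
\end{sbpara}

\subsection{Abelian varieties over $k$}

An {\it algebraic class} is the class of a cycle with rational coefficients.

\begin{sbthm}[\cite{OAI} with \cite{M99}, \cite{M02}; see \cite{M26} Theorems 3.1 and 3.6]\label{t:input}
Let $B$ be an abelian variety of dimension $g$ over $k$.

{\rm(1)} The algebraic classes form a $\Q$-structure of $H^{2r}(B,\Ql(r))^\tau$, and the intersection pairing on algebraic classes is perfect.

{\rm(2)} For $L$ ample and $2r\le g$, the form $(-1)^r\int x^2L^{g-2r}$ is positive definite on primitive algebraic classes of codimension $r$.
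\end{sbthm}

\begin{sbpara}\label{posB}
Let $\psi$ be the Weil pairing of a polarization of $B$. We regard $(V_\ell B)^{\otimes2m}(-m)$ as a summand of the primitive cohomology of $B^{2m}$. The form $\psi^{\otimes 2m}$ is then rational and definite on its algebraic classes. It is positive, since its value on the $m$-th power of the polarization tensor is $(2g)^m$.
\end{sbpara}

\subsection{Log abelian varieties (review)}

\begin{sbpara}\label{logpt}
A principally polarized log abelian variety over an fs log point $e$ with finite residue field corresponds to a polarized log $1$-motif (\cite{KKN2}). We enlarge the residue field as needed. Let $Y$ be the lattice tensored with $\Q$, and $B_e$ the abelian part. A lift of Frobenius splits the rational Tate module as
$$H_e=(Y^\vee\otimes\Ql(1))\oplus V_\ell B_e\oplus(Y\otimes\Ql).$$
A homomorphism $M_e/\mathcal O_e^\times\to\mathbb N$ gives a positive semidefinite form $P$ on $Y$, which is definite if the homomorphism lies in the interior of the cone. The corresponding logarithm of monodromy is $N_P:Y\to Y^\vee$, $y\mapsto P(y,\cdot)$, extended by zero (\cite{KKN} 1.3.6). We fix the sign of the Weil pairing $\psi$ once and for all so that $\psi(N_Py,y')=P(y,y')$.
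\end{sbpara}

\begin{sbpara}\label{alg}
Put $E=Y\oplus Y^\vee$, with $Y$ in degree $1$ and $Y^\vee$ in degree $-1$. Put $V_e=H_e^{\otimes2n}(-n)$. The space $\bigoplus_iV_e(i)^\tau$ is a direct sum of spaces $E^{\otimes2a}\otimes((V_\ell B_e)^{\otimes2m}(-m))^\tau$ with $a+m=n$. By Theorem \ref{t:input} it has a $\Q$-structure $\bV=\bigoplus\bV^i$, where $\bV^i\subset V_e(i)^\tau$ has degree $2i$. We call the elements of $\bV$ {\it algebraic}.

This applies in particular to a semistable abelian scheme over a curve over $k$, at a boundary point of the curve.
\end{sbpara}

\section{The results and their proofs}

\subsection{Statements}

Let $C$ be a smooth projective curve over $K$, let $j:U\to C$ be a dense open subscheme, and let $A$ be an abelian scheme over $U$. Put $H=V_\ell A$.

\begin{sbthm}\label{t:main}
For all $i$ and $n\geq0$, the representation $H^i(C_\Kb,j_*H^{\otimes n})$ is pure of weight $i-n$.
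\end{sbthm}

\begin{sbthm}\label{t:total}
Let $X$ be a smooth proper variety over $K$ containing $A$ as an open subscheme. Assume that $(X\smallsetminus A)_\Kb$ is stratified by torsors under semiabelian varieties. Then $H^i(X_\Kb,\Ql)$ is pure of weight $i$ for all $i$.
\end{sbthm}

The assumption holds for the toroidal compactifications of $A$ (\cite{FC} Chapter VI, \cite{Ku}, \cite{KKN4}), whose degenerate fibers are finite unions of orbits of the semiabelian part.

We will use the following result, proved in Section 3.

\begin{sbthm}\label{t:transport}
Let $D$ be a smooth projective connected curve over $k$, and $B$ a principally polarized abelian scheme over a dense open $D^\circ\subset D$, with semistable reduction. Then $H^0(D^\circ,(V_\ell B)^{\otimes2m}(-m))^\tau$ has a basis of sections which are algebraic at every closed point of $D$, in the sense of \ref{alg} at the boundary.
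\end{sbthm}

\subsection{First reductions}

\begin{sbprop}\label{p:van}
Put $V=H^{\otimes2n}(-n)$. Then $H^1(C_\Kb,j_*V(1))^{G_K}=0$.
\end{sbprop}

\begin{sbpara}
We show that this proposition, for all $K$, $A$ and $n$, implies Theorem \ref{t:main}. Geometric monodromy is semisimple, so $H^0$ is a direct summand of a fiber and is pure by \cite{SGA7} IX. Duality gives the case of $H^2$.

Let $W=H^1(C_\Kb,j_*H^{\otimes n})$. We may assume that inertia acts unipotently. The eigenvalues of Frobenius are Weil numbers of integral weights (\cite{RZ}, \cite{dJ}). The Frobenius semisimplification of $W$ is a sum of Jordan blocks for $N$, and purity means that each block has average weight $1-n$. Suppose that this fails. By Poincar\'e duality some block has average weight $2-n+z$, with $z\ge0$ an integer.

Let $E_0$ be a Tate curve. By the Clebsch--Gordan rule, for suitable $m$ the space $W\otimes(V_\ell E_0)^{\otimes m}$ has a block of length $z+1$ and average weight $2-n-m+z$. So on the kernel of $N$, Frobenius has an eigenvalue $\beta$ of weight $2-n-m$.

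By Honda--Tate theory (\cite{M94} 2.7), after extending $K$ there are an abelian variety $A_0$ with good reduction and integers $r,n'$ such that $\beta^{-1}q^{1-n'}$ is an eigenvalue on $(V_\ell A_0)^{\otimes r}$. Comparing weights gives $n+m+r=2n'$. This contradicts Proposition \ref{p:van} for $A\times E_0\times A_0$ and $n'$.
\end{sbpara}

\begin{sbpara}\label{model}
We begin the proof of Proposition \ref{p:van}. We may extend $K$, pass to a finite \'etale cover of $U$, and change $A$ by an isogeny. So assume that $A$ has a principal polarization and a full level structure of level at least $3$ and prime to $p$.

The moduli space of log abelian varieties attached to a fan is proper (\cite{KKN} Theorem 2.2.2). Take the closure of the graph of the moduli map and apply semistable reduction for curves. After extending $K$ we obtain a regular strictly semistable model $\cC$ of $C$ to which the moduli map extends, and in which $C\smallsetminus U$ extends to disjoint sections. Give $\cC$ the log structure defined by the complement of $U$. Then $A$ extends to a log abelian variety over $\cC$.

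Let $C_v$ be the components of $\cC_k$. The {\it special points} $e$ are the nodes and the points of the above sections, which we call {\it cusps}. Let $C_v^\circ$ be the complement of the special points in $C_v$.
\end{sbpara}

\begin{sbpara}\label{MV}
The local monodromies of $V$ on $\cC$ are tame and unipotent. Abhyankar's lemma and proper base change give an exact sequence
\begin{multline*}
0\to H^0(U_{K^{ur}})\to\bigoplus_vH^0(v)\to\bigoplus_{\text{nodes}}H^0(e)\\
\to H^1(U_{K^{ur}})\to\bigoplus_vH^1(v)\to\bigoplus_{\text{nodes}}H^1(e),
\end{multline*}
with coefficients in any twist of $V$. Here $H^*(e)$ is the cohomology of the local monodromy group $\Z_\ell(1)^2$. On $C_v^\circ$, the nearby cycles of $V$ form a lisse sheaf, again denoted by $V$, with a nilpotent operator $N$. The group $H^*(v,V(1))$ is the hypercohomology on $C_v^\circ$ of $[V(1)\xrightarrow{N}V]$.

Let $\bar c$ be a Galois invariant element of $H^1(C_\Kb,j_*V(1))\subset H^1(U_\Kb,V(1))$. Inertia has cohomological dimension one, so $\bar c$ lifts to a class
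$$c\in H^1(U_{K^{ur}},V(1))^\tau.$$
We will show that $c$ is the cup product of the Kummer class of $\pi$ with a global section of $V$. This gives $\bar c=0$.
\end{sbpara}

\subsection{The special points}

This subsection is linear algebra, modelled on the norm estimates for nilpotent orbits (\cite{CKS}).

\begin{sbpara}
Let $e$ be a special point. We use the notation of \ref{logpt} and \ref{alg}, and put $S=\psi^{\otimes2n}$. For a positive definite real form $P$ on $Y$, the operator $N_P$ and the grading define an action of $\mathfrak{sl}_2$ on $E_\R$, hence on $\bV_\R$. Its Weyl element $w_P$ sends $y\in Y$ to $-N_Py$ and $N_Py$ to $y$. The form $\psi(x,w_Px)$ on $E_\R$ is positive definite. By \ref{posB}, so is
$$\|x\|^2_P=S(x,w_Px)\qquad(x\in\bV_\R).$$
The isotypic components are orthogonal. We have $S(x,x)=\|x\|_P^2$ on invariants, and $S(x,x)=-\|x\|_P^2$ in degree $0$ of the three-dimensional representations.
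\end{sbpara}

\begin{sbpara}
Let $C_v$ pass through $e$. Let $P_0$ be the form attached to the divisor $C_v$, and $P_1$ the form attached to the other boundary divisor through $e$. Put $\dot P=P_1-P_0$ for a node and $\dot P=P_1$ for a cusp. The form $P(s)=P_0+s\dot P$ is positive definite for $0<s<1$ in the first case and for $0<s<\infty$ in the second.

Put $N=N_{P_0}$, $\delta=N_{\dot P}$ and $N(s)=N+s\delta$. Then $N$ is the operator of \ref{MV}, and $\delta$ is the logarithm of the monodromy of the lisse sheaf $V$ on $C_v^\circ$ around $e$. The Koszul complex shows that $H^1(e,V(1))^\tau=\bH_e\otimes\Ql$, where
$$\bH_e=\{u(s)=u_0+su_1\mid u_i\in\bV^0,\ Nu_1=\delta u_0\}/\{N(s)y\mid y\in\bV^1\}.$$
For a node, exchanging the two components replaces $s$ by $1-s$. A class is {\it constant} if it has a representative with $u_1=0$ and $Nu_0=\delta u_0=0$. The constant classes form a subspace.
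\end{sbpara}

\begin{sbpara}\label{flux}
Let $Y''$ be the kernel of $P_0$, on which $\dot P$ is positive definite, and let $Y'$ be its orthogonal complement for $\dot P$. Write $\delta=\delta'+\delta''$ accordingly. The pairs $(Y',P_0)$ and $(Y'',\dot P)$ define commuting copies $\fs'$ and $\fs''$ of $\mathfrak{sl}_2$, with lowering operators $N$ and $\delta''$. Their gradings add up to the grading of $\bV$. Let $\bI\subset\bV^0$ be the space of vectors invariant under both.

We say that $u\in\bH_e$ has {\it boundary value} $\alpha\in\bI$ at $v$ if it has a representative with $u_0=\alpha$. For such a representative and $\beta\in\bI$, put
$$\Phi_{v,e}(u;\beta)=S(u_1,\beta).$$
This is well defined: if $Ny=0$, then $S(\delta y,\beta)=-S(y,\delta'\beta)=0$, because $\delta'\beta$ has $\fs'$-degree $-2$ and so lies in the image of $N$.
\end{sbpara}

\begin{sblem}\label{l:edge}
{\rm(1)} Let $e$ be a node on $C_v$ and $C_{v'}$, and let $u\in\bH_e$ have boundary values $\alpha$ and $\alpha'$. Then $\Phi_{v,e}(u;\alpha)+\Phi_{v',e}(u;\alpha')\le0$.

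{\rm(2)} Let $e$ be a cusp. If $u\in\bH_e$ has boundary value $\alpha$, and has some representative with $u_1=0$, then $\Phi_{v,e}(u;\alpha)\le0$.

In both cases equality implies that $u$ is constant.
\end{sblem}

\begin{proof}
Write $u(s)=\alpha(s)+N(s)y(s)$ with $\alpha(s)$ invariant under the $\mathfrak{sl}_2$ of $P(s)$. Put
$$f(s)=\|\alpha(s)\|^2_{P(s)}=S(u(s),u(s))-S(N(s)y(s),N(s)y(s)).$$
This rational function depends only on the class $u$.

{\it Convexity.} Translate a given interior point to $s=0$, so that for the moment $P(0)$ is definite. We may assume that $u_0$ is invariant. Write $u_1=\alpha_1+Ny$ with $\alpha_1$ invariant. Then $N^2y=\delta u_0$. Under the adjoint action $\delta$ lies in a three-dimensional representation, so $y$ lies in a sum of such. Since $N(s)u(s)=2sN^2y+O(s^2)$, we have $y(s)=2sy+O(s^2)$. Hence
\begin{equation*}\tag{$*$}
f(s)=\|u_0\|^2+2S(u_0,u_1)s+(\|\alpha_1\|^2+3\|Ny\|^2)s^2+O(s^3).
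\end{equation*}
Thus $f$ is convex, and $u$ is constant if $f$ is affine.

{\it An estimate.} Return to the original coordinate. If $x\in\bV^0$ and $Nx=0$, then $\|x\|_{P(s)}$ is bounded as $s\to0$. Indeed the components of $x$ have $\fs'$-degree $-m\le0$, hence $\fs''$-degree $m\geq0$, and the squared norm of such a component is $O(s^m)$.

{\it The slope at the boundary.} Take $u_0=\alpha$. Split $\bV$ into the $\fs''$-invariants and their orthogonal complement; $f$ splits accordingly. On the first summand only $P(s)|_{Y'}$ matters. This form is definite at $s=0$, so $(*)$ applies. The component of $u(s)$ in the second summand is $sx$ with $Nx=0$, and contributes $O(s^2)$. Therefore $f'(0)=2\Phi_{v,e}(u;\alpha)$.

For a node the sum in (1) is $(f'(0)-f'(1))/2$, and we conclude by convexity. For a cusp take a representative with $u_1=0$, so that $\delta u_0=0$. Norms on $\bV^0$ do not change when $P$ is scaled. The estimate, applied to $P_1+s^{-1}P_0$, shows that $f$ is bounded as $s\to\infty$. A bounded convex function has $f'(0)\le0$, with equality only if it is constant.
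\end{proof}

\subsection{The components}

\begin{sbpara}\label{comp}
Fix $v$ and let $M$ be the monodromy filtration of $N$ on $C_v^\circ$. There the log abelian variety has constant degeneration, with a constant lattice $Y_v$ and an abelian part $B$. We have $\gr_1H=Y_v\otimes\Ql$ and $\gr_0H=V_\ell B$, and $\gr_iV$ is pure of weight $i$. At a special point $Y_v\otimes\Q\cong Y'$, and the grading of $\fs'$ splits $M$.

Let $\cP$ be the primitive part of $\gr_0V$. It is a sum of sheaves $(V_\ell B)^{\otimes2m}(-m)$ with multiplicity spaces defined over $\Q$. By Theorem \ref{t:transport}, $H^0(C_v^\circ,\cP)^\tau$ has a $\Q$-structure $\bI_v$ whose elements $\alpha$ are algebraic at all points. In particular the value $\alpha_e$ at a special point lies in the space $\bI$ of \ref{flux}.

Put $B'=\mathrm{Hom}(Y_v,B)$, polarized by $\psi'=P_0^{-1}\otimes\psi$. The log $1$-motif gives a section $x$ of $B'$. Its Kummer class $\kappa\in H^1(C_v^\circ,V_\ell B')$ is the extension class of $H/M_{-1}H$. Identify $V_\ell B'$ with the part of degree $-1$ of $\mathfrak{sp}(\gr H)$. For $\alpha\in\bI_v\otimes\Ql$ define
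$$\varphi_\alpha:V_\ell B'\to\gr_{-1}V,\qquad\xi\mapsto\xi\alpha.$$
Then $\kappa(\alpha)=\varphi_\alpha(\kappa)$ is the obstruction to lifting $\alpha$ to $M_0V/M_{-2}V$. This class is {\it interior}, that is, it comes from $H^1_c$, because $\alpha_e$ is a lift near $e$.
\end{sbpara}

\begin{sbpara}\label{res}
We recall a residue formula. Let $0\to\Ql\to\mathcal E\to\mathcal F\to0$ be an exact sequence of lisse sheaves on $C_v^\circ$, with a retraction $r_e:\mathcal E\to\Ql$ near each puncture. Let $\epsilon\in H^1(\mathcal F^\vee)$ be the coboundary of $1$ in the dual sequence. The $r_e$ lift $\epsilon$ to $H^1_c(\mathcal F^\vee)$. Up to sign, the image of this lift in $H^1_c(\mathcal E^\vee)$ is the coboundary of $(r_e)_e$. So if $a\in H^1(\mathcal E(1))$ has interior image $\bar a\in H^1(\mathcal F(1))$, duality gives
$$\sum_e\mathrm{res}_e(r_ea)=\{\bar a,\epsilon\}.$$
Here $\{\ ,\ \}$ is the cup product pairing on interior classes, with its universal sign fixed by this formula.

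On Kummer classes of sections of a polarized abelian scheme, the cup product pairing equals the N\'eron--Tate pairing up to a universal sign (\cite{Schn}). With our conventions it is {\it minus} the N\'eron--Tate pairing. To check this, let $y\in Y_v$. Apply the formula to the pushout of $M_0H$ along $\psi(\cdot,y):M_{-1}H\to\Ql(1)$, with $a$ the coboundary of $y$. We find that the Kummer class of $y$ has square $\sum_e\dot P_e(y,y)$, where $y$ is lifted to $Y'$. Now take an elliptic curve as base, $B$ the constant family with that fiber, $Y_v=\Z$, and $x$ the identity. The period of the $1$-motif is $\pi$ times a rational section of $(x,x)^*$ of the inverse Poincar\'e bundle (\cite{FC} Chapter II). The numbers $\dot P_e(1,1)$ are the orders of this section, and their sum is $-2$.
\end{sbpara}

\begin{sblem}\label{l:height}
Put $h_v(\alpha,\beta)=\{N^{-1}\kappa(\alpha),\kappa(\beta)\}$, where $N^{-1}:\gr_{-1}V\to\gr_1V(1)$ and the coefficients are paired by $S$. Then $h_v$ is rational on $\bI_v$. For $\alpha\in\bI_v$ we have $h_v(\alpha,\alpha)\ge0$, with equality only if $\kappa(\alpha)=0$.
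\end{sblem}

\begin{proof}
Define an endomorphism $\Theta$ of $V_\ell B'$ by
$$\psi'(\Theta\xi,\xi')=-S(N^{-1}\varphi_\alpha\xi,\varphi_\beta\xi').$$
By Zarhin's theorem \cite{Za}, $\Theta\in\mathrm{End}(B')\otimes\Ql$. It is algebraic at a closed point, so it lies in $\mathrm{End}(B')\otimes\Q$. By \ref{res}, $h_v(\alpha,\beta)$ is the N\'eron--Tate pairing $\langle\Theta x,x\rangle$, which is rational.

Let $\beta=\alpha$. Since $\alpha$ is $\fs'$-invariant, $\varphi_\alpha$ takes values in a sum of spaces $J\otimes(V_\ell B)^{\otimes(2n-a)}$, suitably twisted. Here $a$ is odd and $J$ is the space of lowest vectors of the two-dimensional $\fs'$-representations in $(Y'\oplus Y'^\vee)^{\otimes a}$. On the corresponding highest vectors the Weyl element acts as $-N$. Hence $-\psi^{\otimes a}(N^{-1}\cdot,\cdot)$ is positive definite on $J$. By \ref{posB}, for $\gamma\in\mathrm{End}(B')\otimes\Q$ we obtain
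$$\mathrm{Tr}(\gamma^\dagger\Theta\gamma)\ge0,\quad\text{with equality only if }\varphi_\alpha\gamma=0,$$
where $\dagger$ is the Rosati involution. So $\Theta$ is symmetric with nonnegative eigenvalues, and $\varphi_\alpha$ vanishes on its kernel.

The N\'eron--Tate pairing is positive definite on $B'(C_v^\circ)\otimes\R$, as $k$ is algebraic over a finite field. Thus $\langle\Theta x,x\rangle\ge0$. Equality forces $\Theta x=0$ modulo torsion, and then $\varphi_\alpha(\kappa)=0$.
\end{proof}

\begin{sblem}\label{l:vertex}
Let $c_e\in\bH_e\otimes\Ql$ be the restriction of $c$. There is $\alpha_v\in\bI_v\otimes\Ql$ such that $c_e$ has boundary value $\alpha_{v,e}$ for each special point $e$ of $C_v$, and
$$\sum_{e\in C_v}\Phi_{v,e}(c_e;\beta_e)=h_v(\alpha_v,\beta)\qquad\text{for all }\beta\in\bI_v.$$
\end{sblem}

\begin{proof}
Let $\widetilde\cP\subset M_0V$ be the inverse image of $\cP$. For $i=0,1$ put $F_i=[M_iV(1)\to\widetilde\cP]$, a subcomplex of $[V(1)\to V]$. The map $N:(V/M_1V)(1)\to V/\widetilde\cP$ is injective, and its cokernel has weights $\ge1$. So the restriction of $c$ to $v$ comes from a class $c_v\in H^1(C_v^\circ,F_1)^\tau$.

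Let $\alpha_v\in H^0(\cP)$ and $a\in H^1(M_1V(1))$ be the images of $c_v$. The image $\bar a\in H^1(\gr_1V(1))$ satisfies $N\bar a=\kappa(\alpha_v)$. As $M_{-1}=NM_1$, the restriction of $c_v$ to $e$ is represented by $u_0=\alpha_{v,e}$ and some $u_1\in M_1V_e$.

Apply \ref{res} to $a$ and the pushout of $M_1V/M_{-1}V$ along $S(\cdot,\beta):\gr_0V\to\Ql$. The retractions are $r_e=S(\cdot,\beta_e)$; they are invariant because $\delta\beta_e\in M_{-2}$. We have $\epsilon=\kappa(\beta)$, and the residue at $e$ is $S(u_1,\beta_e)$.
\end{proof}

\subsection{End of the proofs}

\begin{sbpara}
Let $\mathbf Z$ be the $\Q$-vector space of families $z=((\alpha_v),(u_e))$, with $\alpha_v\in\bI_v$ and $u_e\in\bH_e$, satisfying the following conditions: $u_e$ has boundary value $\alpha_{v,e}$ whenever $e\in C_v$, and at a cusp $u_e$ has a representative with $u_1=0$. Define a rational bilinear form by
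$$Q(z,z')=\sum_v\Big(h_v(\alpha_v,\alpha'_v)-\sum_{e\in C_v}\Phi_{v,e}(u_e;\alpha'_{v,e})\Big).$$
Let $\mathbf Z_0$ be the subspace on which all $\kappa(\alpha_v)$ vanish and all $u_e$ are constant. By Lemmas \ref{l:edge} and \ref{l:height}, $Q(z,z)=0$ implies $z\in\mathbf Z_0$. So the left kernel of $Q$ lies in $\mathbf Z_0$, and this inclusion persists after tensoring with $\Ql$.

The class $c$ defines an element of $\mathbf Z\otimes\Ql$; the condition at the cusps holds because $\bar c$ is interior. By Lemma \ref{l:vertex} this element is in the left kernel. We conclude that {\it all $\kappa(\alpha_v)$ vanish and all $c_e$ are constant.}
\end{sbpara}

\begin{sbpara}
We finish the proof of Proposition \ref{p:van}, and hence of Theorem \ref{t:main}. Since $\bar a=0$, the class $c_v$ comes from $H^1(C_v^\circ,F_0)^\tau$. Let $a_0\in H^1(M_0V(1))^\tau$ be the image of a lift.

At a special point this lift is represented by $u_0=\beta+Ny\in\widetilde\cP$ and $u_1=\delta y\in M_0$, where $N\beta=\delta\beta=0$ and $y\in\bV^1\otimes\Ql$. Since $\beta\in\widetilde\cP$, we have $Ny\in\widetilde\cP$ and so $y\in M_1$. The component of $y$ of $\fs'$-degree $1$ has $\fs''$-degree $1$ and is killed by $\delta''$, so it is zero. Thus $y\in M_0$, and $a_0$ is interior. But $H^1_c(C_v^\circ,M_0V(1))$ has weights $\le-1$ by \cite{WII}. Hence $a_0=0$.

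So $c_v$ comes from a section $u_v\in H^0(C_v^\circ,\widetilde\cP)^\tau$. We have $Nu_v\in H^0(M_{-3}V(-1))^\tau=0$. At a node, $u_v-u_{v'}$ has degree $0$ and lies in both the kernel and the image of $N(1/2)$, so it vanishes. The $u_v$ therefore glue to $u\in H^0(U_{K^{ur}},V)$.

Up to sign, the cup product of $u$ with the class of $\pi$ agrees with $c$ in every $H^1(v,V(1))$. By \ref{MV} the difference comes from $\bigoplus_e H^0(e,V(1))^\tau$. This space is zero, since $H^0(e,V(1))$ has weights $\le-2$. \qed
\end{sbpara}

\begin{sbpara}
We prove Theorem \ref{t:total}. The compactly supported cohomology of a variety over $K$ has Deligne's geometric weight filtration $W$, which is stable under $G_K$. Call the variety {\it good} if each $\gr^W_wH^i_c$ is pure of weight $w$. By strictness and \ref{pure}, if two among a variety, a closed subvariety and its complement are good, so is the third. Abelian varieties are good, and by the Gysin sequence so are semiabelian varieties.

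It remains to see that $A$ is good. Multiplication by an integer splits its cohomology into the groups $H^a_c(U_\Kb,\bigwedge^bH^\vee)$. Their graded pieces are the groups of Theorem \ref{t:main}, up to summands and twists, together with those of the cokernel of the map from global invariants to local invariants at the boundary. The graded pieces of the local invariants are kernels of maps between pure representations of equal weight, built from the abelian parts of the degenerate fibers. So all of them are pure. \qed
\end{sbpara}

\section{Rationality}

In this section varieties are smooth and projective over $k$ unless otherwise stated. We use the weak and hard Lefschetz theorems freely. Theorem \ref{t:input} is needed only in \ref{s:tr}.

\subsection{Motivated classes}

\begin{sbpara}
Put $\Pi=\prod_{\ell\ne p}\Ql$ and $H^i(X)=\prod_{\ell\neq p}H^i(X,\Ql)$. This is a free $\Pi$-module, the characteristic polynomial of Frobenius on it is rational, and the K\"unneth projectors are algebraic (\cite{KM}).

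Following Andr\'e \cite{An}, the {\it motivated classes} are the smallest system of $\Q$-subspaces which contains the algebraic classes and the inverses of the hard Lefschetz isomorphisms, and is stable under pullback, pushforward and cup product. Let $\cM$ be the resulting category of motives. Let $R\subset\Pi$ be the ring of motivated classes on the point. Traces and determinants of motivated endomorphisms lie in $R$.

Hard Lefschetz holds over $\Z_\ell$ for almost all $\ell$ (\cite{Ga}). So $R$ lies in the ring $\A$ of finite adeles away from $p$.
\end{sbpara}

\begin{sbthm}\label{t:R}
$R=\Q$.
\end{sbthm}

Put $\cG=\Q_{>0}\cdot(R^\times)^2$. We will show that $1+sb^2\in\cG$ for all $b\in R$ and $s\in\Q_{>0}$. This allows us to bisect adelic angles indefinitely, which forces them to be rational.

\begin{sbpara}
Let $X$ be connected of dimension $d$, let $L$ be ample, and let $\sigma\in H^{2d-m}(X)$ be motivated, with $m\le d$ even. Put
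$$\langle\sigma\rangle_L=\int\sigma\cdot(L^{d-m})^{-1}\sigma\in R.$$
We call $(X,L,\sigma)$ a {\it denominator} if $\sigma$ is algebraic, $L\sigma=0$ and $\langle\sigma\rangle_L\in\Q^\times$. External products of denominators are denominators. Multiplying by the primitive class of $\PP^1\times\PP^1$, we can always arrange that $m>0$.
\end{sbpara}

\begin{sblem}\label{l:den}
For each $b\in R$ there is a denominator $\sigma$ such that $b\sigma$ is algebraic.
\end{sblem}

\begin{proof}
Call a class {\it fractional} if its external product with some denominator is algebraic. Fractional classes are stable under sums, pullback, pushforward and cup product. So it suffices to show that the inverse of $L^{d-i}$ on $H^i(X)$ is fractional. We use induction on $i$.

By induction the projector onto the primitive part $P^i$ is fractional, and so is the Lefschetz form $q$ on $P^i$. Let $r$ be the rank of $P^i$. The multilinear form $\sigma'=\det(q(x_a,y_{a'}))$ on $(P^i)^{2r}$ is a fractional class on $X^{2r}$. It is killed by the product polarization, and $\langle\sigma'\rangle$ is $\pm(r!)^2$ divided by a multinomial coefficient. So its product with a suitable denominator is a denominator. By Cramer's rule, $q^{-1}\otimes\sigma'$ is a signed sum of tensor products of copies of $q$ and of the identity of $P^i$. It is therefore fractional, and so is $q^{-1}$.
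\end{proof}

\subsection{Discriminants}

\begin{sbprop}\label{p:disc}
Let $Y$ be connected of dimension $m+1$, with $m>0$ even. For ample rational classes $L$ and $L'$, the determinant of $L^{-1}L'$ on $H^m(Y)$ lies in $\cG$.
\end{sbprop}

\begin{sbpara}\label{vol}
Let $M$ be a motive of even degree and rank $r$, with a symmetric form which identifies it with its dual in $\cM$. A {\it volume} of $M$ is a motivated $\omega\in\bigwedge^rM$ with $(\omega,\omega)\in\Q^\times$. Its {\it sign} is the sign of this number. We use the following rules.

(a) If two of $M$, $M'$, $M\perp M'$ have volumes, so has the third, and the signs multiply. The sum $M\perp M$ always has a positive volume.

(b) If $I\subset M$ is an isotropic direct summand, volumes of $M$ correspond to volumes of $I^\perp/I$. The sign changes by $(-1)^{\mathrm{rank}\,I}$.

(c) Suppose that the Frobenius $F$ of some model, normalized to be an isometry, acts on $M$ with rational characteristic polynomial and without the eigenvalues $\pm1$. Then $M$ has a positive volume.

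The first two rules are multilinear algebra. For (c), take the Pfaffian of $F-F^{-1}$. Its square is $\prod|\lambda-\bar\lambda|^2\in\Q_{>0}$, the product being over the pairs of conjugate eigenvalues. This is the classical computation of a discriminant from an isometry.
\end{sbpara}

\begin{sblem}\label{l:refl}
Let $V$ be an orthogonal lisse $\Ql$-sheaf of even rank on a smooth geometrically connected scheme over a finite field. Assume that its geometric monodromy is generated by reflections in vectors which span $V$ and are conjugate up to sign. Then every dense open set contains a closed point whose Frobenius has no eigenvalue $\pm1$.
\end{sblem}

\begin{proof}
By Chebotarev's theorem it suffices to find such an element in the geometric monodromy group. By \cite{WII} 4.4.2 this group is Zariski dense in the orthogonal group, where the claim is clear, or finite. In the second case it is an irreducible Coxeter group of even rank $r$. In type $D_r$, take an element with characteristic polynomial $(T^{r-2}+1)(T^2+1)$. In the other types a Coxeter element will do.
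\end{proof}

\begin{sbpara}\label{DM}
We recall the facts on mixed motives that we need. Let $\DM$ denote constructible \'etale motives with rational coefficients, and $h(X)$ the cohomological motive of $X$. There are the six operations and a monoidal nearby cycle functor $\Psi$, all compatible with $\ell$-adic realization. The unipotent part $\Psi^u$ is a summand of $\Psi$, and there is a triangle $i^*j_*\to\Psi^u\xrightarrow{N}\Psi^u(-1)$ (\cite{Ay} \S\S9--11).

Bondarko's weight complex functor \cite{Bo} is exact and symmetric monoidal (\cite{Ao}). It gives a functor $\wc:\DM(k)\to K^b(\cM)$. Using the decomposition by Frobenius weights, we identify the cohomology of a motive with that of its weight complex.

Suppose that a regular projective family over a curve has a strictly semistable fiber without triple points, with normalization $X^0$ and double locus $X^1$. Then $\wc\Psi$ of the family is the Rapoport--Zink complex
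$$h(X^1)(-1)[-2]\longrightarrow h(X^0)\longrightarrow h(X^1)$$
in degrees $-1,0,1$, given by Gysin and restriction maps (cf.\ \cite{BGV} \S4).

A complex over $\cM$ is {\it split} if it is isomorphic in $K^b(\cM)$ to one with zero differentials. Summands and tensor products of split complexes are split. A map between split complexes is zero if it is zero on cohomology.
\end{sbpara}

\begin{sblem}\label{l:W}
Let $W$ have even dimension $m$ and even Euler characteristic, and be connected if $m>0$. Then $H^m(W)$ has a volume of sign $\varepsilon(W)=(-1)^{b_0+b_2+\dots+b_{m-2}}$, where the $b_i$ are the Betti numbers of $W$.
\end{sblem}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. The idea is to degenerate a general double cover of $W$ to two copies of $W$.

{\it Step 1. Double covers.} Let $L$ be sufficiently ample. For $g\in H^0(W,L^2)$ with smooth zero locus, let $V$ be the anti-invariant cohomology of the double cover $y^2=g$. It is concentrated in degree $m$. Its rank $r=\chi(W)-\chi(\{g=0\})$ is even.

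The discriminant in $H^0(W,L^2)$ is irreducible, and its inertia groups act by reflections (\cite{SGA7} XV, XVII). Inertia at infinity acts through $-1$. On a general affine line the monodromy is tame, so $-1$ lies in the group generated by the reflections. Hence the vanishing cycles span $V$. Moreover the quotient of the monodromy group by the reflections defines an \'etale cover of projective space, so it is trivial. By Lemma \ref{l:refl} and \ref{vol} (c), we can choose $g$ in any dense open set so that $V$ has a positive volume at $g$.

{\it Step 2. The degeneration.} Fix $h\in H^0(W,L)$ with smooth zero locus $D$. Take $g$ general as above, and consider the family $y^2=h^2+tg$. The variety $\Sigma=\{h=g=0\}$ is smooth. For $t\ne0$ each fiber has at most one singular point, an ordinary double point.

Pass to a cover $C$ of the $t$-line, \'etale over $0$, with ramification index $2$ at $\infty$ and at the nodal values, on which $\det V$ is trivial. Choose points of $C$ over $0$ and $\infty$ and denote them by the same symbols. The fiber at $\infty$ is $y^2=g$. Let $j:C^\circ\to C$ be the locus of smooth fibers and $i:Z\to C$ its complement. The volume at $\infty$ extends to a flat section $\xi$ of $\det V$.

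At a nodal fiber, blowing up the node gives a semistable fiber with two components. One of them is a quadric, and the double locus is a hyperplane section of it. Over $t=0$ the equation is $(y-h)(y+h)=tg$, and a small resolution has fiber $W\cup_D\mathrm{Bl}_\Sigma W$.

In both cases the complex of \ref{DM} is split. By duality it suffices to check that restriction to the double locus is a split surjection onto a summand. For the quadric this is clear. For $D$, the image is that of $H^a(W)\to H^a(D)$. By the Lefschetz theorems this map is split injective in $\cM$ for $a\le m-1$, and split surjective for $a\ge m$.

So for $z\in Z$, the determinant of the anti-invariant nearby motive is an object $\Delta_z$ of $\cM$ of rank one, which is self-dual. The section $\xi$ specializes to a generator $\xi_z$ of its cohomology. We write $\Delta_\infty$ for $\det V_\infty$.

{\it Step 3. The class $\xi_0$ is motivated.} The $r$-fold fiber power of the resolved family over $C$ is log smooth. So it has a projective resolution $f:X\to C$ which is an isomorphism over $C^\circ$. We have $\dim X=rm+1$. Put $\cK=f_*\Q\in\DM(C)$. Write $j^*\cK=\cV\oplus\cV'$, where $\cV$ is the part on which all $r$ involutions act by $-1$. Its realization is $V^{\otimes r}[-rm]$.

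Choose an ample class $\mathcal L$ on $X$ which over $C^\circ$ is a multiple of the pullback of the product polarization of $W^r$. As $\mathrm{Pic}(C^\circ)$ is torsion, over $C^\circ$ it is a rational combination of the $r$ ramification divisors. Each of these is fixed pointwise by one of the involutions. Hence cup product with $\mathcal L$ is zero on $\cV$.

Let $\cK'$ be the homotopy fiber of $\cK\to j_*\cV'$. Then $j^*\cK'=\cV$ and $i^!\cK'=i^!\cK$. The composite $\cK'\to\cK\xrightarrow{\mathcal L}\cK(1)[2]$ vanishes on $C^\circ$, so it factors through $i_*i^*\cK'$. This gives maps $\phi_z:i_z^*\cK'\to h(X)(1)[2]$.

The inclusion $\Delta_z\to\wc\Psi_z\cV$ lands in the unipotent part and is killed by $N$, since these assertions can be checked on cohomology. So it lifts to $\wc(i_z^*j_*\cV)$. Consider the triangle
$$i_z^!\cK\to i_z^*\cK'\to i_z^*j_*\cV.$$
Up to a twist, $i_z^!\cK$ is dual to the motive of the proper scheme $X_z$, so its weight complex lies in degrees $\le0$. Therefore $\mathrm{Hom}(\Delta_z,\wc(i_z^!\cK)[1])=0$, and the inclusion lifts further to $\rho_z:\Delta_z\to\wc(i_z^*\cK')$.

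The classes $\xi$ and $\rho_z(\xi_z)$ agree in $H^{rm}(i_z^*j_*\cV)$, which is the space of local invariants. So they glue to a class in $H^{rm}(C,\cK')$. Its image $x\in H^{rm}(X)$ satisfies $\mathcal Lx=\sum_z\phi_z\rho_z(\xi_z)$. Thus
$$x=\sum_{z\in Z}\lambda_z(\xi_z),\qquad\text{where }\lambda_z=\mathcal L^{-1}\phi_z\rho_z\text{ is motivated}.$$

Restrict to the fiber at $\infty$ and project to $\Delta_\infty$. Then $\lambda_z$ gives a motivated map $\Delta_z\to\Delta_\infty$, say $\xi_z\mapsto a_z\xi_\infty$ with $a_z\in\Pi$, and $\sum a_z=1$. Since $(\xi_z,\xi_z)=(\xi_\infty,\xi_\infty)$, the adjoint map sends $\xi_\infty$ to $a_z\xi_z$. Hence $a_z\xi_z$ is motivated and $a_z^2\in R$.

The $a_z$ are integral over $R$ and have sum $1$. By the lying-over theorem there are $r_z\in R$ with $\sum r_za_z^2=1$. The class $\sum r_z\lambda_z(a_z\xi_z)$ on $X$ is motivated. The flat section of $\det V$ which it defines agrees with $\xi$ at $\infty$, so it equals $\xi$. Its image under $h(X)\to\wc\Psi_0\cV\to\Delta_0$ is $\xi_0$, which is therefore motivated.

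{\it Step 4. Conclusion.} Let $V_{-1},V_0,V_1$ be the graded pieces of the limit of $V$ at $0$. The outer ones are dual, of rank $b_{m-1}(D)-b_{m-1}(W)$, which is even by hard Lefschetz. So $\xi_0$ gives a positive volume of $V_0$.

The complex of \ref{DM} gives an isotropic summand $I\cong H^{m-2}(D)$ in
$$H^m(W)\perp H^m(\mathrm{Bl}_\Sigma W)=H^m(W)\perp H^m(W)\perp H^{m-2}(\Sigma).$$
The quotient $I^\perp/I$ is the orthogonal sum of $V_0$ and of $H^m(W)$ with its form doubled. The Euler characteristic of $\Sigma$ is even, because its class in $D$ is divisible by $2$. So $H^{m-2}(\Sigma)$ has even rank, and the change of sign of its form under blowing up is harmless. By induction and \ref{vol}, $H^m(W)$ has a volume of sign $\varepsilon(\Sigma)(-1)^{b_{m-2}(W)}=\varepsilon(W)$.
\end{proof}

\begin{sbpara}
We prove Proposition \ref{p:disc}. We may assume that $b_m(Y)$ is even. Otherwise blow up a point and subtract the same small multiple of the exceptional divisor from $L$ and $L'$; the determinant is unchanged.

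Let $W$ be a smooth divisor in a large multiple of $L$ which is divisible by $2$. Then $\chi(W)$ is even, and so is the rank of the vanishing cohomology. By Picard--Lefschetz theory and Lemma \ref{l:refl}, we can choose $W$ so that the vanishing cohomology has a positive volume. By Lemma \ref{l:W}, its orthogonal complement $H^m(Y)$, with the form $\int xyL$, has a volume $\omega$. Its sign does not depend on $L$.

Let $\omega'$ be the volume obtained in the same way from $L'$. Then $\omega'=s\omega$ with $s\in R$, and $s$ is a unit by symmetry. Comparing squares gives $s^2\det(L^{-1}L')\in\Q_{>0}$. \qed
\end{sbpara}

\subsection{Positive quadratic expressions}

We apply hard Lefschetz to projective bundles, an idea that goes back to Bloch and Gieseker \cite{BG}.

\begin{sblem}\label{l:small}
Let $X$ be connected of dimension $d$, and let $\sigma\in H^{2d-m}(X)$ be algebraic, with $0<m\le d$ even. Let $\mathsf N$ be a space of rational divisor classes annihilating $\sigma$, and let $L_0\in\mathsf N_\R$ be ample. Let $b_1,\dots,b_l\in R$ be such that all $b_a\sigma$ are algebraic. Then
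$$1+\Big(\sum_a\epsilon_ab_a\Big)\langle\sigma\rangle_L\in\cG$$
for all $(L,\epsilon)\in\mathsf N\times\Q^l$ in a real neighborhood of $(L_0,0)$.
\end{sblem}

\begin{proof}
Put $Y=X^5$, with the product polarization again denoted by $L$, and put $\nu=5d-m$. Let $\Gamma\in H^{2\nu}(Y)$ be the sum, over the ten pairs of factors, of the class with $\sigma$ in these two factors and a point in the other three. Then $\Gamma$ is killed by $\mathsf N$, and $2\nu>\dim Y$. For $\eta\in R$, let $\mathsf d(\eta)$ be the determinant of the form $\int xy(L^\nu+\eta\Gamma)$ on $H^m(Y)$, divided by its value at $\eta=0$. It can equally be computed on the primitive part $P^m(Y)$.

{\it Computation of $\mathsf d(\eta)$.} Write $H^*(X)=\Pi[L]\oplus H'$ orthogonally. This decomposes $H^m(Y)$ according to the set $I$ of factors in which $H'$ occurs. As $L\sigma=0$, the form given by $\Gamma$ only pairs $I=\{a\}$ with $I=\{a'\}$ for $a\neq a'$, and $I=\{a,a'\}$ with itself. The ten blocks with $|I|=2$ have equal determinants in $R$.

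On the blocks with $|I|=1$, the form of $\Gamma$ is $\sum_{a\ne a'}\sigma_a\otimes\sigma_{a'}$, where $\sigma_a$ has $\sigma$ in the factor $a$ and points elsewhere. The $\sigma_a$ are orthogonal for the dual Lefschetz form. They have square $c_L\langle\sigma\rangle_L$, with $c_L\in\Q_{>0}$ continuous in $L$. Putting $\eta'=c_L\eta\langle\sigma\rangle_L$, we get
$$\mathsf d(\eta)=(1+4\eta')(1-\eta')^4\cdot(\text{a tenth power in }R).$$
It remains to show that $\mathsf d(\sum\epsilon_ab_a)\in\cG$ for small $\epsilon$, uniformly for $L$ near $L_0$.

{\it Realization of $\mathsf d(\eta)$.} A multiple of $\pm b_a\Gamma$ is the Chern character of an element of $K_0(Y)$. Such an element is the class of a vector bundle minus a multiple of a negative power of an ample line bundle from $\mathsf N$. After twisting and taking direct sums, we obtain bundles $E_a^\pm$ of a common rank with total Chern class $1\pm nb_a\Gamma$, for some integer $n>0$.

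Let $P$ be the fiber product of the $\PP(E_a^\pm)$ over $Y$, with tautological classes $\xi_a^\pm$. Fix a small $t\in\Q_{>0}$ and put
$$M_\epsilon=L+\sum_a\big((t+\epsilon_a)\xi_a^++(t-\epsilon_a)\xi_a^-\big).$$
This class is ample for $(L,\epsilon)$ near $(L_0,0)$. Let $q_\epsilon(x,y)=\int xyM_0^{\dim P-m-1}M_\epsilon$ on $H^m(P)$. Apply Proposition \ref{p:disc} to a complete intersection of dimension $m+1$ of divisors in multiples of $M_0$. It gives $\det q_\epsilon/\det q_0\in\cG$.

The only nonzero Segre classes of $E_a^\pm$ are $1$ and a multiple of $b_a\Gamma$, and $L\Gamma=0$. So $P^m(Y)$ is orthogonal to the rest of $H^m(P)$, which is spanned by the $P^i(Y)$ with $i<m$ times monomials in $L$ and the $\xi_a^\pm$. On this rest, $q_\epsilon$ is a sum of Lefschetz forms tensored with rational matrices depending only on $t$ and $\epsilon$. Its contribution to the ratio is rational, and positive for small $\epsilon$. On $P^m(Y)$ we find
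$$q_\epsilon(x,y)=c\int_Yxy\Big(L^\nu+c'\sum_a\epsilon_ab_a\Gamma\Big),$$
with $c,c'\in\Q^\times$ independent of $L$ and $\epsilon$. This proves the lemma.
\end{proof}

\begin{sbprop}\label{p:square}
For $b\in R$ and $s\in\Q_{>0}$ we have $1+sb^2\in\cG$.
\end{sbprop}

\begin{proof}
For small $s$ this follows from Lemmas \ref{l:den} and \ref{l:small}. Fix a real $s_0>0$. By connectedness, it is enough to show that for rational $s$ near $s_0$ the elements $1+sb^2$ are units with a common class modulo $\cG$. We do this by constructing a Lefschetz form divisible by $1+s_0b^2$.

Take a denominator $(X,L,\sigma)$ with $m>0$ and $b\sigma$ algebraic. Keep the notation $Y,\nu,\Gamma,\sigma_a$ of the last proof. Let $X_1=\PP(E)$, where $E$ is a bundle on $Y$ of rank $e+1>\nu$ whose total Chern class is $1$ plus a nonzero multiple of $b\Gamma$. Let $\xi$ be the tautological class. Put $\sigma_{(1)}=\xi^e\sum\sigma_a$, and let $v$ be the sum of the five pullbacks of $(L^{d-m})^{-1}\sigma$.

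The class $\sigma_{(1)}$ is killed by $L$ and $\xi$, and $\int v\sigma_{(1)}\in\Q^\times$. Both $vL^\nu$ and $v\Gamma$ are nonzero rational multiples of $\sum\sigma_a$. Hence
$$v(L+x\xi)^{e+\nu}=f(x,b)\sigma_{(1)},\qquad f(x,T)=x^e(c_1+c_2x^\nu T),\quad c_1,c_2\in\Q^\times.$$
Fix $t\in\Q_{>0}$ with $L+t\xi$ ample.

On $X_1^n\times\PP^n$, let $h$ be the hyperplane class and put
$$M(x)=\sum_{i=1}^n(L_i+(t+x)\xi_i)+(c-x)h=M(0)+xD.$$
Let $X_2=\PP(\mathcal O\oplus\mathcal O(D))$ over this product, with tautological class $\zeta$, so that $\zeta^2=D\zeta$. For $c>0$ and small $\eta>0$ the class $M=M(0)+\eta\zeta$ is ample. Put $\sigma_{(2)}=\zeta h^n\sigma_{(1)}^{\boxtimes n}$. It is killed by the $L_i$, $\xi_i$, $h$ and $\zeta$, and $b^i\sigma_{(2)}$ is algebraic for $i\le n$. From the identity
$$M^{a+1}=M(0)^{a+1}+(a+1)\,\zeta\int_0^\eta M(x)^a\,dx$$
we see that the Lefschetz isomorphism of $M$ sends $v^{\boxtimes n}$ to a fixed nonzero rational multiple of $F_{c,\eta}(b)\sigma_{(2)}$, where
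$$F_{c,\eta}(T)=\int_0^\eta\big(f(t+x,T)(c-x)\big)^n\,dx.$$
So for rational $c$ and $\eta$, the element $F_{c,\eta}(b)$ is a unit, and its inverse is a fixed rational multiple of $\langle\sigma_{(2)}\rangle_M$.

Put $T_0=\sqrt{-1/s_0}$, and let $\lambda$ be the logarithmic derivative of $f(x,T_0)$ at $x=t$. Then $\mathrm{Re}\,\lambda>0$ and $\mathrm{Im}\,\lambda\ne0$. As $n\to\infty$,
$$\frac{nF_{c,y/n}(T_0)}{(cf(t,T_0))^n}\longrightarrow\int_0^y\exp\big((\lambda-1/c)x\big)\,dx,$$
locally uniformly in $(c,y)\in\R_{>0}^2$. The limit vanishes at $1/c=\mathrm{Re}\,\lambda$, $y=2\pi/|\mathrm{Im}\,\lambda|$, and has nonzero Jacobian there as a map to $\mathbb C=\R^2$. So for large $n$ there are real $c_0,\eta_0$, with $M$ ample, such that
$$F_{c_0,\eta_0}(T)=(1+s_0T^2)G_0(T),\qquad G_0\in\R[T].$$

Choose rational $(c,\eta)$ close to $(c_0,\eta_0)$, and a rational polynomial $G$ of degree at most $n-2$ close to $G_0$. For rational $s$ near $s_0$, the polynomial $(1+sT^2)G-F_{c,\eta}$ has small coefficients. Apply Lemma \ref{l:small} to $\sigma_{(2)}$, the elements $1,b,\dots,b^n$, and the ample class given by $(c_0,\eta_0)$. It gives $(1+sb^2)G(b)/F_{c,\eta}(b)\in\cG$, as required.
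\end{proof}

\subsection{Proof of Theorem \ref{t:R}}

\begin{sbpara}
Let $\Q(\theta)$, with $\theta^2\in\Q_{<0}$, be an imaginary quadratic field in which $p$ is inert. Let $T$ be its torus of elements of norm one. By Proposition \ref{p:square}, for $b\in R$ the element
$$z(b)=\frac{b+\theta}{b-\theta}\in T(R)$$
is defined. We claim that $z(b)\in T(\Q)\,z(b')^2$ for some $b'\in R$.

Write $b^2-\theta^2=rs^2$ with $r\in\Q_{>0}$ and $s\in R^\times$. Then $r$ is a local norm at infinity and at all $\ell\ne p$. By the product formula and Hasse's theorem, $r=\rho\bar\rho$ with $\rho\in\Q(\theta)$. The element $w=(b+\theta)/(\rho s)$ lies in $T(R)$, and $w^2=(\bar\rho/\rho)z(b)$.

By Lemma \ref{l:small}, $b-t$ is a unit for all rational $t$ with $|t|$ large. Squares of rational points are dense in $T(\R)$. So we can choose such a $t$ and $\mu\in T(\Q)$ with $\mu^2=(\bar\rho/\rho)z(t)$. Then $w^2-\mu^2$ is a unit, and hence so is $w-\mu$. The element $b'=\theta(w+\mu)/(w-\mu)$ is fixed by conjugation, so it lies in $R$, and $w=\mu z(b')$. This proves the claim.
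\end{sbpara}

\begin{sbpara}
By iteration, $z(b)\in T(\Q)T(\A)^{2^n}$ for all $n$. Let $\mathbf K$ be the maximal compact subgroup of $T(\A)$. The group $T(\A)/T(\Q)\mathbf K$ is finite. So is $T(\Q)\cap\mathbf K$, because $p$ is inert. Hence a power of $z(b)$ lies in $T(\Q)\cdot\bigcap_n\mathbf K^{2^n}$. As $p$ is odd, $\mathbf K$ has a component at $2$, and this has a pro-$2$ subgroup of finite index. So for some $a>0$,
$$z(b)^a=\mu\kappa\qquad\text{with }\mu\in T(\Q),\ \kappa\in\mathbf K,\ \kappa_2=1.$$
In particular the component $b_2\in\Q_2$ is algebraic over $\Q$.

Suppose that $b_2=0$. Then $\mu=\pm1$, so $z(b)\in\mathbf K$. The same holds for all rational multiples of $b$ and all choices of $\theta$. If $b_\ell\ne0$, choose $\theta$ with $\ell$ split and a multiple of $b$ which is $\ell$-adically very close to $\theta$. This is a contradiction. Hence $R\to\Q_2$ is injective, and $R$ is an algebraic field extension of $\Q$. It embeds in $\Ql$ for all $\ell\ne p$, so it equals $\Q$ by Chebotarev's theorem. \qed
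\end{sbpara}

\subsection{Proof of Theorem \ref{t:transport}}\label{s:tr}

\begin{sblem}\label{l:lift}
Let $f:X\to D$ be a morphism onto a curve, with a smooth fiber $X_y$. Fix $\ell$, and let $r:H^i(X)\to H^i(X_y)$ be the restriction. There is a motivated map $\lambda:H^i(X_y)\to H^i(X)$ such that $r\lambda$ is the identity on the monodromy invariants of $H^i(X_y,\Ql)$.
\end{sblem}

\begin{proof}
Let $L$ be ample on $X$. By the Lefschetz decomposition it suffices to treat the space $I$ of primitive invariants, with $\nu=\dim X_y-i\ge0$. Let $r_*$ be the Gysin map. Put $\lambda_0=(L^{\nu+1})^{-1}r_*L^\nu$ and $\Theta=r\lambda_0$. Since $rr_*=0$, the image of $\Theta$ lies in $I$.

We show that $\Theta$ is injective on $I$, using the decomposition theorem and relative hard Lefschetz (\cite{BBD}). The perverse filtration on $H^i(X)$ has steps $-\nu-2$, $-\nu-1$, $-\nu$. The lowest is the image of $r_*$ and the next is the kernel of $r$. Let $u\in I$, put $x=\lambda_0u$, and suppose $rx=0$. Then $x$ has perversity $\le-\nu-1$, while $L^{\nu+1}x=r_*L^\nu u$ has perversity $\le\nu$. By relative hard Lefschetz, $x=r_*u'$ for some $u'$. Monodromy is semisimple, so we may take $u'$ invariant, and $r_*$ is injective on invariants. Thus $u=Lu'$, and $u=0$ since it is primitive.

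By Theorem \ref{t:R} the characteristic polynomial of $\Theta$ is rational. So its inverse on $I$ is $g(\Theta)$ for some $g\in\Q[T]$. Take $\lambda=\lambda_0g(\Theta)$.
\end{proof}

\begin{sbpara}
By Theorems \ref{t:R} and \ref{t:input}, the $\ell$-adic component of a motivated class on an abelian variety over $k$ is algebraic. Indeed it lies in the Tate part, and its intersection numbers with algebraic classes are rational.

To prove Theorem \ref{t:transport}, we may pass to a finite Galois cover of $D$ and average afterwards. So assume that $B^{2m}$ has a smooth projective compactification $X\to D$ (\cite{FC} Chapter VI, \cite{Ku}). Fix $y\in D^\circ$. The value at $y$ of a section in the Tate part is a $\Ql$-linear combination of algebraic classes. By Lemma \ref{l:lift}, the Tate part is therefore spanned by sections $\alpha$ induced by motivated classes on $X$. Such an $\alpha$ is motivated, hence algebraic, at every point of $D^\circ$.

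Let $z$ be a boundary point. After a further cover, $B$ is an isogeny factor of the Jacobian of a curve with strictly semistable reduction at $z$. The complex of \ref{DM} for this curve is split. Its part of degree one consists of the homology and cohomology of the dual graph and of $H^1$ of the components. These are the lattice, its dual and the abelian part of the Jacobian (\cite{SGA7} IX \S12). Pull back our motivated class to the $2m$-th power of the curve and apply $\wc\Psi_z$. We see that the limit of $\alpha$ is a motivated class in the corresponding tensor power. It is therefore algebraic in the sense of \ref{alg}. \qed
\end{sbpara}

\section{Complements}

\subsection{Further cases}

\begin{sbpara}
Theorem \ref{t:main} applies to every lisse sheaf which becomes, on a finite \'etale cover of $U$, a direct summand of a Tate twist of some $(V_\ell A)^{\otimes n}$. This covers the standard local systems on any curve in a Shimura variety of PEL type, at any level and with any ramification at $p$. By the Kuga--Satake construction (\cite{K3}) it also covers the tensor powers of $H^2$ of a polarized family of K3 surfaces.
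\end{sbpara}

\begin{sbpara}
Let $A$ be an abelian scheme over a smooth dense open subset of a normal projective variety $X$ of any dimension $d$ over $K$. Then $IH^i(X_\Kb,(V_\ell A)^{\otimes n})$ is pure of weight $i-n$ for $i\le1$ and for $i\ge2d-1$. Indeed, by the weak and hard Lefschetz theorems the groups with $i\le1$ are direct summands of those of a general linear curve section. The others follow by duality.
\end{sbpara}

\subsection{What is not proved}

\begin{sbpara}
We do not treat $p=2$. Section 3 uses double covers, reflections and the $2$-adic realization.

Nor do we treat the remaining degrees over a base of higher dimension, or arbitrary families over a curve. The equality cases in Lemmas \ref{l:edge} and \ref{l:height} require that the Tate classes of the fibers be spanned by algebraic classes on which the Hodge--Riemann form is definite. For this we rely on Theorem \ref{t:input}, which concerns abelian varieties only.
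\end{sbpara}

\end{document}
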